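\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\ex{\mathrm{ex}}
\def\cK{\mathcal{K}}
\let\sm=\setminus

\begin{document}

\title{Tur\'an's problem for large cliques: beyond de Caen's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1983 de Caen proved that a large $3$-uniform hypergraph without a clique on $t$ vertices misses a proportion of at least $(2-o(1))/t^2$ of all triples. Tur\'an's constructions miss a proportion of $(4+o(1))/t^2$. We show that de Caen's bound is not asymptotically sharp as $t\to\infty$: the constant $2$ can be replaced by $(6/5)^5=2.48832$. The resulting estimate is explicit and holds for every number $n\ge 2t$ of vertices. It also improves the general lower bound on the independence number of $3$-uniform hypergraphs with given average degree.

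The proof applies the link multigraph method to cliques of all orders at once.
\end{abstract}

\maketitle

\section{Introduction}

Having determined how many edges a graph without a clique of given order can have, Tur\'an~\cite{Tu41} raised the same question for hypergraphs. It has not been answered for a single non-trivial clique, not even asymptotically, and Erd\H{o}s~\cite{Er81} offered prizes both for one case and for the general solution.

Throughout this article a \emph{hypergraph} is $3$-uniform. We write $K^{(3)}_t$ for the complete hypergraph on $t$ vertices and $\ex(n,K^{(3)}_t)$ for the largest number of edges in an $n$-vertex hypergraph not containing it. By the averaging argument of Katona, Nemetz, and Simonovits~\cite{KNS64}, the \emph{Tur\'an density}
\[
	\pi\bigl(K^{(3)}_t\bigr)=\lim_{n\to\infty}\frac{\ex(n,K^{(3)}_t)}{\binom n3}
\]
exists. The classical estimates for general $t$ are
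\begin{equation}\label{eq:classical}
	\frac{2}{(t-1)(t-2)}\le 1-\pi\bigl(K^{(3)}_t\bigr)\le\frac{4}{(t-1)^2}\,.
\end{equation}

The right inequality comes from constructions of Tur\'an, which he conjectured to be optimal. For odd $t$, one splits the vertices evenly into $(t-1)/2$ classes and takes all triples not lying in a single class. The left inequality is due to de Caen~\cite{dC83}, who extended a counting argument of Moon and Moser~\cite{MM62} and thereby improved upon~\cite{KNS64} and upon work of Spencer~\cite{Sp72}. We refer to the surveys of Sidorenko~\cite{Si95} and Keevash~\cite{Ke11} for further history.

For very small cliques much more is known. Chung and Lu~\cite{CL99} refined the counting for the tetrahedron, Razborov~\cite{Ra10} brought flag algebras to bear on it, and a recent computation of Jeong, Park, Im, Lee, and Yang~\cite{JPILY} gives $\pi(K^{(3)}_4)<0.558$. Such computations treat one clique at a time. For large $t$ the two sides of~\eqref{eq:classical} differ by a factor of two, and to the best of our knowledge the leading constant on the left has not been improved since 1983. In particular, it has remained undecided whether de Caen's bound is asymptotically sharp.

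Our main result shows that it is not. From now on we put
\[
	\gamma=(6/5)^5=2.48832\,.
\]

\begin{thm}\label{thm:main}
For all integers $t\ge 3$ and $n\ge 2t$ we have
\[
	\ex\bigl(n,K^{(3)}_t\bigr)\le\binom n3-\frac{\gamma}{6}\cdot\frac{(n-2t)^3}{(t+1)^2}\,.
\]
In particular,
\[
	\pi\bigl(K^{(3)}_t\bigr)\le 1-\frac{\gamma}{(t+1)^2}\,.
\]
\end{thm}

The density bound is stronger than de Caen's for every $t\ge 24$. Since $t$ is allowed to grow with $n$, the theorem also applies to sparse hypergraphs after taking complements.

\begin{cor}\label{cor:indep}
Every hypergraph with $n$ vertices and average degree $d\ge 16$ has an independent set of size at least
\[
	\sqrt{\frac{\gamma}{2}}\,\Bigl(1-\frac{4}{\sqrt d}\Bigr)^{3/2}\frac{n}{\sqrt d}-2\,.
\]
\end{cor}

For $1\ll d\ll n^2$ the coefficient of $n/\sqrt d$ tends to $\sqrt{\gamma/2}>1.115$. The bounds of Spencer~\cite{Sp72}, of Caro and Tuza~\cite{CT91}, and of de Caen~\cite{dC83} give the coefficients $2/3$, $\Gamma(3/2)\approx0.886$, and $1$, respectively. Disjoint unions of cliques show that it cannot exceed $\sqrt2$.

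We stress that Theorem~\ref{thm:main} does not determine the true constant in~\eqref{eq:classical}, and that we make no claim about higher uniformities.

The proof rests on the \emph{link multigraph method}, which was introduced by de Caen and F\"uredi~\cite{dCF00} for the Fano plane and developed in~\cite{FS05,KS05}. We follow the form given to it by Bellmann and Reiher~\cite{BR}, who determined the Tur\'an number of the Fano plane for all $n$. They take a clique, bound the number of edges meeting it in one vertex by superimposing the links of its vertices, and then remove the clique and use induction on $n$. In their setting the cliques have order at most five, and the multigraph is constrained by a forbidden configuration. Here we average over the cliques of each order $j$, and the constraint comes from exchanging a vertex of the clique for a vertex outside. This yields one new inequality for every $j$. Combined with the Cauchy--Schwarz step of Moon--Moser and de Caen, these inequalities produce a vertex of small degree, which is removed in the induction step.

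\subsection*{Organisation.}
Section~\ref{sec:pre} contains the notation for counting cliques, a lemma on small hypergraphs, and an estimate for sequences of real numbers. Link multigraphs are studied in Section~\ref{sec:multi}. Theorem~\ref{thm:main} and Corollary~\ref{cor:indep} are deduced in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

\subsection{Cliques}\label{subsec:cliques}

Let $H=(V,E)$ be a hypergraph on $n\ge 2$ vertices. A triple of vertices is \emph{missing} if it is not an edge. A \emph{clique} is a set of vertices containing no missing triple, so every set of size at most two is a clique. We denote the largest size of a clique by~$\omega$, the family of cliques of size $j$ by $\cK_j$, and their number by $k_j$.

For a clique $J$ set
\[
	X(J)=\{u\in V\sm J\colon J\cup\{u\}\text{ is a clique}\}\,.
\]
The \emph{conflict graph} $G_J$ has vertex set $X(J)$, and two of its vertices $u$, $v$ are adjacent if $J\cup\{u,v\}$ is not a clique.

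For $0\le j\le\omega$ there are $(j+1)k_{j+1}$ pairs $(J,u)$ with $J\in\cK_j$ and $u\in X(J)$. Hence the average size of $X(J)$ over $J\in\cK_j$ is
\[
	x_j=\frac{(j+1)k_{j+1}}{k_j}\,.
\]
For $j<\omega$ let $\Delta_j$ be the average of the degree $d_{G_J}(u)$ over these pairs $(J,u)$, and put $\Delta_\omega=0$. Then
\begin{equation}\label{eq:edges}
	\sum_{J\in\cK_j}2e(G_J)=k_jx_j\Delta_j\qquad\text{for }0\le j\le\omega\,.
\end{equation}
Notice that $x_1=n-1$, $x_\omega=0$, and $\Delta_0=0$. The following observation is the only part of the argument in~\cite{MM62,dC83} that we need.

\begin{fact}\label{fact:MM}
If $0\le j<\omega$, then $x_{j+1}\ge x_j-\Delta_j-1$.
\end{fact}

\begin{proof}
We count the triples $(J,u,v)$ with $J\in\cK_j$ and $u,v\in X(J)$. There are $k_jx_j$ of them with $u=v$, and by~\eqref{eq:edges} there are $k_jx_j\Delta_j$ of them with $uv\in E(G_J)$. In each of the remaining ones $J\cup\{u,v\}$ is a clique of size $j+2$, so their number is $(j+2)(j+1)k_{j+2}=k_jx_jx_{j+1}$. The Cauchy--Schwarz inequality now gives
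\[
	k_jx_j(1+\Delta_j+x_{j+1})=\sum_{J\in\cK_j}|X(J)|^2\ge k_jx_j^2\,,
\]
and we may divide by $k_jx_j>0$.
\end{proof}

\subsection{Small hypergraphs}\label{subsec:small}

In this subsection $M$ is an arbitrary family of triples on a finite set. Later it will consist of the missing triples inside a set that is close to being a clique.

\begin{dfn}\label{dfn:fork}
A pair $T$ of vertices is a \emph{cover} of $M$ if it meets every triple of $M$. It is a \emph{kernel} of $M$ if $M\ne\varnothing$ and $T$ is contained in every triple of $M$. A \emph{fork} of $M$ is a pair $(u,\{v,w\})$, where $u$, $v$, $w$ are distinct vertices, such that
\begin{enumerate}
\item[$\bullet$] every triple of $M$ contains at least two of $u$, $v$, $w$;
\item[$\bullet$] some triple of $M$ contains $u$ and $v$, but not $w$;
\item[$\bullet$] and some triple of $M$ contains $u$ and $w$, but not $v$.
\end{enumerate}
We call $u$ the \emph{centre} of this fork, and $uv$, $uw$ its \emph{arms}.
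\end{dfn}

Let $m(T)$ be the number of triples of $M$ containing the pair $T$. We write $a(M)$ for the number of kernels, $c(M)$ for the number of forks, and
\[
	\ell(M)=\sum_{T\text{ a cover of }M}m(T)\,.
\]

\begin{lem}\label{lem:fork}
Every family $M$ of triples satisfies $\ell(M)\ge a(M)+\frac56\,c(M)$.
\end{lem}

\begin{proof}
Every kernel and every arm of a fork is a cover $T$ with $m(T)\ge1$, and no arm is a kernel. Suppose first that each pair $T$ is an arm of at most $2m(T)$ forks. As every fork has two arms, we obtain
\[
	c(M)\le\sum_{T\text{ an arm}}m(T)\le\ell(M)-a(M)\,,
\]
which is more than required.

So we may assume that some pair $T=uv$ is an arm of more than $2m(T)\ge2$ forks. Such a fork is determined by its centre, which is $u$ or $v$, and by its third vertex, which lies outside $T$. There exists a triple of $M$ meeting $T$ in exactly one vertex, and every such triple contains the third vertex. This leaves at most two choices for the third vertex, so $T$ is an arm of at most four forks. It follows that $m(T)=1$ and that $T$ is an arm of at least three forks. In particular, both possible centres occur, and so do two different third vertices $w$ and $w'$.

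The only triples that can meet $T$ in exactly one vertex are therefore $uww'$ and $vww'$. Both belong to $M$, because both centres occur. Let $uvz$ be the unique triple of $M$ containing~$T$. By the definition of a fork, $z$ differs from $w$ and $w'$. Since $T$ is a cover, there are no further triples, and thus
\begin{equation}\label{eq:F5}
	M=\{uww',\,vww',\,uvz\}\,.
\end{equation}

For this family the five pairs $uv$, $uw$, $uw'$, $vw$, $vw'$ are covers, each lying in one triple, whence $\ell(M)\ge5$. There is no kernel. A set of three vertices meeting every triple of~$M$ at least twice contains two of $u$, $v$, $z$, hence at most one of $w$, $w'$, and so it equals $\{u,v,w\}$ or $\{u,v,w'\}$. Each of these two sets supports at most three forks. Consequently $c(M)\le6$, and the desired inequality holds again.
\end{proof}

The exceptional family~\eqref{eq:F5} is the generalised triangle $F_5$, familiar from the work of Frankl and F\"uredi~\cite{FF83}. It alone is responsible for the factor $\frac56$.

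\subsection{Sequences}\label{subsec:seq}

The next lemma solves the recursion that will arise in Section~\ref{sec:multi}. As motivation, its hypothesis is a discrete version of the differential equation $-zz'+\frac56\tau(z')^2=\tau$ for a function $z(\tau)$. The solution with $z(0)=1$ has slope $-\beta$ at time $\tau=\beta(1+\beta^2/6)^2$, and it vanishes when $\beta^2=\frac65$, that is, at time $\sqrt\gamma$.

\begin{lem}\label{lem:seq}
Let $\omega\ge1$ be an integer and let $z_0=z_1\ge z_2\ge\dots\ge z_\omega=z_{\omega+1}=0$ be real numbers. If
\begin{equation}\label{eq:rec}
	z_j(z_j-z_{j+1})+\tfrac56\,j\,(z_{j-1}-z_j)^2\le j
\end{equation}
holds for every $j\in[\omega]$, then $z_1\le(\omega+2)/\sqrt\gamma$.
\end{lem}

\begin{proof}
Put $d_j=z_j-z_{j+1}\ge0$. For $j\in[\omega]$ let $\beta_j$ be the positive solution of
\begin{equation}\label{eq:beta}
	z_j\beta_j+\tfrac56\,j\beta_j^2=j\,,
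	\qquad\text{and set}\qquad
	\vartheta_j=\frac{z_j}{z_j+\frac53\,j\beta_j}\,.
\end{equation}
Since $z_j/j=1/\beta_j-\frac56\beta_j$ is non-increasing in $j$ and $z_\omega=0$, we have
\[
	0<\beta_1\le\dots\le\beta_\omega=\sqrt{6/5}
	\qquad\text{and}\qquad
	1>\vartheta_1\ge\dots\ge\vartheta_\omega=0\,.
\]

Inserting $d_{j-1}^2\ge2\beta_jd_{j-1}-\beta_j^2$ into~\eqref{eq:rec} and using~\eqref{eq:beta}, we find
\[
	z_jd_j+\tfrac53\,j\beta_jd_{j-1}\le j+\tfrac56\,j\beta_j^2=\bigl(z_j+\tfrac53\,j\beta_j\bigr)\beta_j\,.
\]
In other words, $\vartheta_jd_j+(1-\vartheta_j)d_{j-1}\le\beta_j$. Add these inequalities for $j=1,\dots,i$, where $i\in[\omega]$. On the left, each $d_j$ with $1\le j<i$ receives the coefficient $\vartheta_j+1-\vartheta_{j+1}\ge1$, and all other terms are non-negative. Hence
\begin{equation}\label{eq:sum}
	z_1-z_i\le\beta_1+\dots+\beta_i\,.
\end{equation}

Now consider the convex function $g(\beta)=(1+\beta^2/6)^3$, whose derivative is $g'(\beta)=\beta(1+\beta^2/6)^2$. Set $\beta_0=0$ and
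\[
	P_i=z_1+\sum_{j=1}^i(\beta_i-\beta_j)\ge0\qquad\text{for }0\le i\le\omega\,.
\]
For $i\in[\omega]$, the estimate~\eqref{eq:sum} and the definition of $\beta_i$ yield
\begin{equation}\label{eq:P}
	P_i\le z_i+i\beta_i=i\Bigl(\frac1{\beta_i}+\frac{\beta_i}6\Bigr)=i\,\frac{g(\beta_i)}{g'(\beta_i)}\,.
\end{equation}
Writing $\varepsilon_i=\beta_i-\beta_{i-1}\ge0$, we have $P_{i-1}=P_i-i\varepsilon_i+\varepsilon_i$. So~\eqref{eq:P} and the convexity of $g$ imply
\[
	P_{i-1}\le\frac{P_i}{g(\beta_i)}\bigl(g(\beta_i)-\varepsilon_ig'(\beta_i)\bigr)+\varepsilon_i
	\le\frac{P_i}{g(\beta_i)}\,g(\beta_{i-1})+\varepsilon_i\,.
\]
Because of $g(\beta_{i-1})\ge1$ this leads to
\[
	\frac{P_{i-1}}{g(\beta_{i-1})}\le\frac{P_i}{g(\beta_i)}+\varepsilon_i\,.
\]
We sum over $i\in[\omega]$ and apply~\eqref{eq:P} once more. As $g'(\beta_\omega)=(6/5)^{5/2}=\sqrt\gamma$, the outcome is
\[
	z_1=\frac{P_0}{g(\beta_0)}\le\frac{P_\omega}{g(\beta_\omega)}+\beta_\omega
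	\le\frac{\omega}{\sqrt\gamma}+\sqrt{\frac65}
	=\frac{\omega+(6/5)^3}{\sqrt\gamma}<\frac{\omega+2}{\sqrt\gamma}\,.\qedhere
\]
\end{proof}

\section{Link multigraphs}\label{sec:multi}

We return to the hypergraph $H$ and the notation of Subsection~\ref{subsec:cliques}. Let $D$ be the largest number of missing triples through a single vertex, so that $H$ has minimum degree $\binom{n-1}2-D$. It is convenient to record the pairs that are absent from the links, rather than those that are present.

\begin{dfn}
The \emph{complementary link multigraph} $L_I$ of a clique $I$ has vertex set $V\sm I$. The multiplicity of a pair $uv$ in $L_I$ is the number of vertices $w\in I$ such that $uvw$ is missing. We write $e(L_I)$ for the sum of all multiplicities.
\end{dfn}

Each vertex of $I$ contributes at most $D$ to this sum, and therefore
\begin{equation}\label{eq:upper}
	e(L_I)\le|I|\,D\,.
\end{equation}

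There are two sources of edges in $L_I$. First, $L_I$ contains the conflict graph $G_I$. Second, if $J$ is a clique and $uv$, $uw$ are edges of $G_J$, then $uv$ is an edge of the multigraph belonging to the clique $J\cup\{w\}$, although $u$ does not extend this clique. Lemma~\ref{lem:fork} controls how often the same edge is found in this way. To state the resulting inequality we put
\[
	\delta_j=\max(\Delta_j-1,0)\qquad\text{for }0\le j\le\omega\,.
\]

\begin{prop}\label{prop:link}
For every $j\in[\omega]$ we have
\[
	x_j\delta_j+\tfrac56\,j\,\delta_{j-1}^2\le2jD\,.
\]
\end{prop}

\begin{proof}
For a set $Q$ of $j+2$ vertices let $M_Q$ be the family of missing triples contained in $Q$. We evaluate the three quantities of Lemma~\ref{lem:fork}, summed over all such sets $Q$.

A pair $T\subseteq Q$ is a cover of $M_Q$ if and only if $I=Q\sm T$ is a clique. In this case $m(T)$ is the multiplicity of $T$ in $L_I$. So~\eqref{eq:upper} gives
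\begin{equation}\label{eq:ell}
	\sum_Q\ell(M_Q)=\sum_{I\in\cK_j}e(L_I)\le k_j\,jD\,.
\end{equation}

Next, a pair $uv\subseteq Q$ is a kernel of $M_Q$ if and only if $Q\sm\{u\}$ and $Q\sm\{v\}$ are cliques while $Q$ is not. This says that $I=Q\sm\{u,v\}$ is a clique and $uv$ is an edge of $G_I$. Hence~\eqref{eq:edges} yields
\begin{equation}\label{eq:a}
	\sum_Qa(M_Q)=\sum_{I\in\cK_j}e(G_I)=\tfrac12k_jx_j\Delta_j\ge\tfrac12k_jx_j\delta_j\,.
\end{equation}

Finally, let $u,v,w\in Q$ be distinct and put $J=Q\sm\{u,v,w\}$. Every triple of $M_Q$ contains two of $u$, $v$, $w$ if and only if $J\cup\{u\}$, $J\cup\{v\}$, and $J\cup\{w\}$ are cliques. When this happens, the other two conditions in Definition~\ref{dfn:fork} say that $uv$ and $uw$ are edges of~$G_J$. Thus forks correspond to paths with two edges in conflict graphs, and
\[
	\sum_Qc(M_Q)=\sum_{J\in\cK_{j-1}}\ \sum_{u\in X(J)}\binom{d_{G_J}(u)}2\,.
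\]
The double sum has $jk_j$ terms, and the degrees occurring in it have average $\Delta_{j-1}$. By convexity it is at least $\frac12jk_j\Delta_{j-1}(\Delta_{j-1}-1)$. It is also non-negative, so whether or not $\Delta_{j-1}\ge1$ we have
\begin{equation}\label{eq:c}
	\sum_Qc(M_Q)\ge\tfrac12\,jk_j\,\delta_{j-1}^2\,.
\end{equation}

Now sum the inequality of Lemma~\ref{lem:fork} over all $Q$, insert~\eqref{eq:ell},~\eqref{eq:a}, and~\eqref{eq:c}, and divide by $k_j/2$.
\end{proof}

All that the next section requires is the following consequence.

\begin{cor}\label{cor:degree}
If $n\ge2\omega$, then
\[
	D\ge\frac\gamma2\Bigl(\frac{n-2\omega+1}{\omega+2}\Bigr)^2\,.
\]
\end{cor}

\begin{proof}
Since $n>\omega$, some triple is missing and $D>0$. Fact~\ref{fact:MM} implies $x_{j+1}\ge x_j-\delta_j-2$ for $0\le j<\omega$. Starting from $x_1=n-1$ we infer
\[
	x_j\ge n-2\omega+1-(\delta_1+\dots+\delta_{j-1})\qquad\text{for every }j\in[\omega]\,.
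\]
Hence the numbers
\[
	z_j=\frac{\max\bigl(0,\ n-2\omega+1-(\delta_1+\dots+\delta_{j-1})\bigr)}{\sqrt{2D}}\,,\qquad j\in[\omega]\,,
\]
satisfy $0\le z_j\le x_j/\sqrt{2D}$. In particular, $z_\omega=0$. With $z_0=z_1$ and $z_{\omega+1}=0$ we also have
\[
	0\le z_j-z_{j+1}\le\frac{\delta_j}{\sqrt{2D}}\qquad\text{for }0\le j\le\omega\,.
\]
Dividing the inequality of Proposition~\ref{prop:link} by $2D$, we therefore see that~\eqref{eq:rec} holds for every $j\in[\omega]$. Lemma~\ref{lem:seq} now gives
\[
	\frac{n-2\omega+1}{\sqrt{2D}}=z_1\le\frac{\omega+2}{\sqrt\gamma}\,,
\]
which rearranges to the claimed bound.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $t\ge3$. We show by induction on $n\ge2t$ that every $n$-vertex hypergraph $H$ not containing $K^{(3)}_t$ has at least
\[
	\frac\gamma6\cdot\frac{(n-2t)^3}{(t+1)^2}
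\]
missing triples. For $n=2t$ there is nothing to prove.

Let $n>2t$. The largest clique of $H$ has size $\omega\le t-1$, so Corollary~\ref{cor:degree} applies. It provides a vertex $v$ lying in at least
\[
	\frac\gamma2\Bigl(\frac{n-2\omega+1}{\omega+2}\Bigr)^2\ge\frac\gamma2\cdot\frac{(n-2t)^2}{(t+1)^2}
\]
missing triples. Together with the induction hypothesis for $H\sm v$, this shows that the number of missing triples of $H$ is at least
\[
	\frac\gamma6\cdot\frac{(n-2t-1)^3+3(n-2t)^2}{(t+1)^2}\ge\frac\gamma6\cdot\frac{(n-2t)^3}{(t+1)^2}\,.
\]
This completes the induction. The bound on $\pi(K^{(3)}_t)$ follows upon dividing by $\binom n3$ and letting $n$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:indep}]
Let $\alpha\ge2$ be the independence number of the given hypergraph. Since $\sqrt{\gamma/2}<2$, we may suppose that $\alpha+2<2n/\sqrt d$. Then $t=\alpha+1$ satisfies $2t<4n/\sqrt d\le n$. The complementary hypergraph contains no $K^{(3)}_t$ and has $dn/3$ missing triples. Theorem~\ref{thm:main} thus yields
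\[
	\frac{dn}3\ge\frac\gamma6\cdot\frac{(n-2t)^3}{(\alpha+2)^2}
	\ge\frac\gamma6\Bigl(1-\frac4{\sqrt d}\Bigr)^3\frac{n^3}{(\alpha+2)^2}\,,
\]
and it remains to solve for $\alpha$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR}
L.~Bellmann and C.~Reiher, \emph{Tur\'an's Theorem for the Fano plane}, Combinatorica \textbf{39} (2019), 961--982. arXiv:1804.07673.

\bibitem{CT91}
Y.~Caro and Zs.~Tuza, \emph{Improved lower bounds on $k$-independence}, J. Graph Theory \textbf{15} (1991), 99--107.

\bibitem{CL99}
F.~Chung and L.~Lu, \emph{An upper bound for the Tur\'an number $t_3(n,4)$}, J. Combin. Theory Ser.~A \textbf{87} (1999), 381--389.

\bibitem{dC83}
D.~de Caen, \emph{Extension of a theorem of Moon and Moser on complete subgraphs}, Ars Combin. \textbf{16} (1983), 5--10.

\bibitem{dCF00}
D.~de Caen and Z.~F\"uredi, \emph{The maximum size of $3$-uniform hypergraphs not containing a Fano plane}, J. Combin. Theory Ser.~B \textbf{78} (2000), 274--276.

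\bibitem{Er81}
P.~Erd\H{o}s, \emph{On the combinatorial problems which I would most like to see solved}, Combinatorica \textbf{1} (1981), 25--42.

\bibitem{FF83}
P.~Frankl and Z.~F\"uredi, \emph{A new generalization of the Erd\H{o}s--Ko--Rado theorem}, Combinatorica \textbf{3} (1983), 341--349.

\bibitem{FS05}
Z.~F\"uredi and M.~Simonovits, \emph{Triple systems not containing a Fano configuration}, Combin. Probab. Comput. \textbf{14} (2005), 467--484.

\bibitem{JPILY}
G.~Jeong, S.~Park, S.~Im, J.~Lee, and H.~Yang, \emph{A new upper bound for the Tur\'an density of the tetrahedron} (2026), arXiv:2609.27495.

\bibitem{KNS64}
Gy.~Katona, T.~Nemetz, and M.~Simonovits, \emph{On a problem of Tur\'an in the theory of graphs}, Mat. Lapok \textbf{15} (1964), 228--238.

\bibitem{Ke11}
P.~Keevash, \emph{Hypergraph Tur\'an problems}, Surveys in Combinatorics 2011, London Math. Soc. Lecture Note Ser., vol.~392, Cambridge Univ. Press, 2011, pp.~83--139.

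\bibitem{KS05}
P.~Keevash and B.~Sudakov, \emph{The Tur\'an number of the Fano plane}, Combinatorica \textbf{25} (2005), 561--574.

\bibitem{MM62}
J.~W. Moon and L.~Moser, \emph{On a problem of Tur\'an}, Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl. \textbf{7} (1962), 283--286.

\bibitem{Ra10}
A.~A. Razborov, \emph{On $3$-hypergraphs with forbidden $4$-vertex configurations}, SIAM J. Discrete Math. \textbf{24} (2010), 946--963.

\bibitem{Si95}
A.~Sidorenko, \emph{What we know and what we do not know about Tur\'an numbers}, Graphs Combin. \textbf{11} (1995), 179--199.

\bibitem{Sp72}
J.~Spencer, \emph{Tur\'an's theorem for $k$-graphs}, Discrete Math. \textbf{2} (1972), 183--186.

\bibitem{Tu41}
P.~Tur\'an, \emph{Eine Extremalaufgabe aus der Graphentheorie}, Mat. Fiz. Lapok \textbf{48} (1941), 436--452.

\end{thebibliography}

\end{document}
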